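\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,appendix}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\Pro}{\mathfrak{P}}
\newcommand{\Rel}{\mathsf{R}}
\newcommand{\Dr}{\mathsf{D}}
\newcommand{\Ki}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Entropy and Thermodynamic Temperature Far from Equilibrium: A Converse of Boltzmann's $H$-Theorem}
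\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Feinberg and Lavine proved that the entropy of a thermodynamical theory can be essentially unique only if all of its states are joined by reversible processes. Can this happen when the states are arbitrarily far from equilibrium? We show that it happens for the hard-sphere Boltzmann gas. By means of a time-dependent external potential alone, the thermally isolated gas can be steered from one phase-space density to within any tolerance of another if and only if the two have the same mass and the second has no less entropy. When heat baths are admitted, every transition permitted by the Clausius-Duhem inequality can be approximated. The entropy of the gas and the temperature scale of the baths are therefore essentially unique, with no assumption of additivity, locality or differentiability. A local temperature of the gas, on the other hand, does not exist.
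\end{abstract}

\tableofcontents

\section{Introduction}

Feinberg and Lavine separated two questions that the classical arguments treat together. The \emph{existence} of an entropy and a thermodynamic temperature follows from a Kelvin-Planck Second Law and the Hahn-Banach Theorem, with no reference to equilibrium \cite{FL1}. Their \emph{uniqueness} holds only if every two states are joined by a reversible element, that is, by a limit of processes whose reverse is also such a limit \cite[Theorem 5.1]{FL2}. Does uniqueness then confine thermodynamics to equilibrium after all? This is the question with which \cite{FL2} closes, and it is raised again in \cite{FL3}. Appendix C of \cite{FL2} gives partial evidence that it does not. Nonequilibrium states of a reacting mixture are there joined reversibly, but only states of equal composition, so that an arbitrary function of composition remains in the entropy.

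Lieb and Yngvason \cite[Theorem 4]{LY} reached a similar criterion by another route. A nonequilibrium entropy is unique exactly when every nonequilibrium state is adiabatically equivalent to an equilibrium state. In their view the underlying comparability of states ``can certainly not be expected in general.''

Both criteria turn uniqueness into a problem of dynamics: which transitions do the equations of a material actually permit? We solve that problem for the basic model of matter far from equilibrium, the Boltzmann equation. The only control is an external potential $U(t,x)$. \emph{The conservation of mass and the $H$-theorem turn out to be the only restrictions on what the gas can be made to do} (Theorem \ref{thm:main}).

To see what this involves, let $f$ be uniform on a ball in phase space and let $g$ be a Gaussian of the same mass and entropy. A potential preserves the volume of every level set of $f$, so a passage from $f$ to $g$ must be effected by collisions. But collisions produce entropy wherever the velocity distribution is not Maxwellian, and there is no entropy to spare. Nevertheless the passage can be made, in both directions, with arbitrarily small error.

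The proof has three ingredients. First, expanding or compressing the gas changes the collision rate by any desired factor. A potential can therefore rearrange phase space while collisions are suspended, and can let one part of the gas relax while the rest is held unchanged. Second, an arbitrarily small portion of the gas can be made into a Maxwellian reservoir of very high phase-space density. Third, by repeated exchanges with this reservoir, the value of $f$ on any cell of phase space can be raised or lowered at will, with negligible production of entropy.

\subsection{Earlier Work}

The uniqueness of Boltzmann's functional was studied by McKean \cite{McKean} for Kac's model and by Vedenyapin \cite{Ved} for the Boltzmann equation. Those results concern functionals of a prescribed form for the unforced equation and do not identify the possible transitions. Our uniqueness statements use external forces, so they do not contain theirs, but they assume nothing about the functional beyond continuity.

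For a gas \emph{without} collisions, Kazandjian, Pozzoli and Sigalotti \cite{KPS} proved that potentials can approximately produce exactly the rearrangements of the initial density. Their proof uses permutations of cubes, as in \cite{Lax}, and the density of compositions of shears \cite{BT}. Proposition \ref{prop:rearr} is their theorem in the presence of collisions and in weighted norms, and its proof follows their outline. The limits that rearrangement places on work extraction and on cooling go back to \cite{Gardner,KP}. That collisions allow reversible changes of phase-space density among equilibria was shown in \cite{Pinkse}. A controllability theorem for the homogeneous Boltzmann equation appears in \cite{BBBH}, but there the control acts on the collision rates themselves. The known protocol for extracting maximal work from a nonequilibrium distribution \cite{Hasegawa} requires a Hamiltonian for which that distribution is canonical, and a potential $U(x)$ cannot in general supply one. We know of no earlier description of the set reachable under the Boltzmann equation with external forces.

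Several devices are borrowed. The scaling in Lemma \ref{lem:scale} is the one behind Boltzmann's breathing solutions (see \cite{GMRT}). Lemma \ref{lem:cold} is evaporative cooling \cite{Hess}. The approximation of a reversible change by many small exchanges with a bath is familiar from quantum thermodynamics \cite{SSP}; here there is no bath, and one must be made from the gas. Time-dependent Gaussian weights are used as in \cite{Ukai}.

\subsection{Plan of the Article}

Section \ref{sec:gas} describes the gas and records the classical facts we need. Section \ref{sec:main} states the converse of the $H$-theorem and its first consequences. Sections \ref{sec:ops} and \ref{sec:conv} contain the proof. In Section \ref{sec:temp} we admit heat baths and take up the uniqueness of entropy and temperature. Section \ref{sec:concl} returns to the role of equilibrium. The analytic estimates are in Appendix \ref{app}.

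\section{The Gas and Its Processes}\label{sec:gas}

As in \cite{FL2}, a \emph{state} belongs to a material point and a \emph{condition} to the whole body. Here a state is a velocity distribution $\sigma(v)\ge0$, and a condition is a density $f(z)\geq 0$ on phase space, $z=(x,v)\in\R^3\times\R^3$. The molecular mass and Boltzmann's constant are $1$. With $\jb z^2=1+|z|^2$, put
\[
\|f\|_k=\int|f|\jb z^k\,dz,\qquad |f|_a=\sup_z|f(z)|e^{a\jb z^2},
\]
and let $L^1_k$ be the space normed by $\|\cdot\|_k$. The same notation is used for functions of $v$ alone. A \emph{Gaussian bound} is a bound on $|f|_a$ for some $a>0$. The density, mass, kinetic energy and entropy of $f$ are
\[
\rho_f=\int f\,dv,\quad N(f)=\int f\,dz,\quad E(f)=\tfrac12\int|v|^2f\,dz,\quad S(f)=-\int f\log f\,dz .
\]
We write $s(\sigma)=-\int\sigma\log\sigma\,dv$ and $H(f|g)=\int(f\log(f/g)-f+g)$. The last integrand is nonnegative. Fatou's lemma, applied to $H(f|e^{-|z|^2})$, shows that $S$ is upper semicontinuous on the nonnegative cone of $L^1_2$, with values in $[-\infty,\infty)$. The same is true of $-\int\rho_f\log\rho_f\,dx$.

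\begin{definition}
The set $\X$ of \textbf{conditions} consists of the nonzero $f\geq0$ in $L^1_2$ with $S(f)>-\infty$. It carries the metric
\[
d(f,g)=\|f-g\|_2+|S(f)-S(g)|.
\]
The set $\G\subset\X$ consists of the continuous conditions that have a Gaussian bound.
\end{definition}

\begin{rem}[\emph{Approximation}]\label{rem:approx}
Truncation, mollification and normalization show that continuous conditions of compact support are dense among the conditions of a given mass. Moreover, every $g\in\X$ is a limit of conditions of the same mass and \emph{strictly greater} entropy. Indeed, take $(1-t)g+tg_1$, where $N(g_1)=N(g)$ and $S(g_1)>S(g)$, and use the concavity and upper semicontinuity of $S$.
\end{rem}

\subsection{Processes}

Fix $0<\gamma\le1$; hard spheres correspond to $\gamma=1$. The collision operator is
\[
Q(f)(v)=\int_{\R^3}\int_{S^2}|v-v_*|^\gamma\big(f(v')f(v_*')-f(v)f(v_*)\big)\,d\omega\,dv_*,
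\]
where $v'$ and $v'_*$ are $\frac12(v+v_*)\pm\frac12|v-v_*|\omega$, and $d\omega$ is a fixed positive multiple of surface measure. Let $M_\theta(v)=(2\pi\theta)^{-3/2}e^{-|v|^2/2\theta}$. Fix also a compact interval $I\subset(0,\infty)$ of bath temperatures. We consider the equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf-\nabla_xU(t,x)\cdot\nabla_vf=Q(f)+\nu(t)\big(\rho_fM_{\theta(t)}-f\big).
\end{equation}
The last term is the usual relaxation model of contact with a bath. It plays no part in the main theorem.

\begin{definition}\label{def:process}
Let $[0,t_*]$ be divided into finitely many closed intervals, on each of which $U$ is smooth, $\nabla_x^2U$ is bounded, and $\nu\geq0$ and $\theta\in I$ are constant. A \textbf{process} is a continuous nonnegative function $f\neq0$ on $[0,t_*]\times\R^6$, with a Gaussian bound uniform in $t$, that satisfies \eqref{eq:B} in integrated form along the characteristics $\dot x=v$, $\dot v=-\nabla_xU$. The process is \textbf{adiabatic} if $\nu\equiv0$. Its \textbf{heating measure} is the signed measure $q$ on $I$ given by
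\[
\int_I\psi\,dq=\int_0^{t_*}\psi(\theta(t))\,\nu(t)\big(\tfrac32N(f)\theta(t)-E(f(t))\big)\,dt .
\]
\end{definition}

Processes can be stopped at any time and run in succession. A process is determined by its controls and its initial condition (Lemma \ref{lem:stab}). The existence of all the processes we use will be part of the proof. Along any process $N$ is constant, $S$ is continuous, and the \emph{Clausius-Duhem inequality}
\begin{equation}\label{eq:CD}
S(f(t_*))-S(f(0))\ \geq\ \int_I\frac{dq}{\theta}
\end{equation}
holds. For adiabatic processes this is the $H$-theorem. The classical argument is recalled in Appendix \ref{app}.

\subsection{Relaxation of a Local State}

Let $M[\sigma]$ be the Maxwellian with the mass, momentum and energy of $\sigma$, with $M[0]=0$. The logarithm of a Maxwellian is a combination of $1$, $v$ and $|v|^2$. Hence, for every Maxwellian $M$,
\begin{equation}\label{eq:gibbs}
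s(M[\sigma])-s(\sigma)=H(\sigma|M[\sigma])\le H(\sigma|M).
\end{equation}
For $\sigma\geq0$ with a Gaussian bound, let $\Rel_\tau\sigma$ be the unique solution of the homogeneous equation $\partial_\tau\sigma=Q(\sigma)$ that conserves mass and energy \cite{MW}. Its entropy does not decrease. We use three published results.
\begin{enumerate}[(R1)]
\item $\Rel_\tau\sigma$ has a Gaussian bound that is uniform in $\tau\geq0$ \cite[Theorem 1]{GPV}.
\item $\Rel_\tau\sigma\to M[\sigma]$ in $L^1$ as $\tau\to\infty$ \cite{Mouhot}. By (R1), the convergence also holds in $L^1_2$, and the entropies converge.
\item If $\sigma_n\to\sigma$ in $L^1_4$, then $\Rel_\tau\sigma_n\to\Rel_\tau\sigma$ in $L^1_2$ \cite{DiBlasio,MW}. This follows from Gronwall's lemma and the standard inequalities
\[
\tfrac{d}{d\tau}\|\sigma\|_4\le C\|\sigma\|_2\|\sigma\|_4,\qquad
\tfrac{d}{d\tau}\|\sigma-\tilde\sigma\|_2\le C\|\sigma+\tilde\sigma\|_4\|\sigma-\tilde\sigma\|_2 .
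\]
\end{enumerate}
For a condition $f$, we define $\Rel_\tau f$ and $M[f]$ by acting on $f(x,\cdot)$ at each $x$.

\begin{rem}[\emph{From states to conditions}]\label{rem:dct}
Both operations preserve $\int f\jb z^2dv$ at each $x$. Suppose that $f_n$ converges in $L^1_2$, that $g_n$ is obtained from $f_n$ by such operations, and that $g_n(x,\cdot)\to g(x,\cdot)$ in $L^1_2(dv)$ for almost every $x$. Then $g_n\to g$ in $L^1_2$, by the generalized dominated convergence theorem. Passing to subsequences, we see in particular that $f\mapsto M[f]$ is continuous on the nonnegative cone of $L^1_2$.
\end{rem}

\section{Adiabatic Accessibility}\label{sec:main}

The following is the principal result of this article.

\begin{theorem}[Converse of the $H$-Theorem]\label{thm:main}
Let $f\in\G$ and $g\in\X$. The following are equivalent:
\begin{enumerate}[(i)]
\item $N(g)=N(f)$ and $S(g)\geq S(f)$.
\item There is a sequence of adiabatic processes, all beginning at $f$, whose final conditions $f_n$ satisfy $d(f_n,g)\to0$.
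\end{enumerate}
\end{theorem}

\begin{rem}
Neither $f$ nor $g$ need be near a Maxwellian, and either may contain vacuum. No bath, auxiliary body or wall is used. Convergence in $d$ includes convergence of the energy, the spatial second moment and the entropy, so none of these can be hidden in a small remnant of the gas.
\end{rem}

That $(ii)$ implies $(i)$ is immediate from \eqref{eq:CD}. Before proving the converse we draw two consequences.

\begin{definition}
For $f,g\in\X$, $g$ is \textbf{adiabatically accessible} from $f$, denoted $f\prec g$, if there are adiabatic processes whose initial and final conditions converge in $\X$ to $f$ and $g$ respectively.
\end{definition}

\begin{corollary}\label{cor:order}
We have $f\prec g$ if and only if $N(f)=N(g)$ and $S(f)\le S(g)$. A continuous function $\tilde S:\X\to\R$ is nondecreasing in every adiabatic process if and only if $\tilde S=\Psi(N,S)$, with $\Psi$ nondecreasing in its second argument.
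\end{corollary}

\begin{proof}
Suppose that $N(f)=N(g)$ and $S(f)\le S(g)$. By Remark \ref{rem:approx}, we can approximate $g$ by some $g'$, and then $f$ by some $f'\in\G$, so that the masses are unchanged and $S(f')<S(g')$. Theorem \ref{thm:main} then gives $f\prec g$. The converse follows from \eqref{eq:CD}. A continuous function that is nondecreasing in adiabatic processes is monotone with respect to $\prec$, and this gives the second assertion.
\end{proof}

Thus any two conditions of equal mass are comparable. In particular, every condition is adiabatically equivalent to the equilibrium of the same mass and entropy in the trap $U_0=|x|^2/2$. These are the properties singled out in \cite[Theorem 4]{LY}.

The work delivered by the gas in an adiabatic process that begins and ends in that trap is the decrease of its total energy $\mathcal E(f)=\frac12\int|z|^2f$.

\begin{corollary}[Maximal work]
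The supremum of the work that $f\in\G$ can deliver in such processes is
\[
\mathcal E(f)-\frac{3}{2\pi e}\,N(f)^{4/3}\exp\frac{S(f)}{3N(f)} .
\]
\end{corollary}

\begin{proof}
Let $N=N(f)$, and choose $\theta$ so that $g=N(2\pi\theta)^{-3}e^{-|z|^2/2\theta}$ has entropy $S(f)$. The subtracted term is $3N\theta=\mathcal E(g)$. Any final condition $f_1$ satisfies $\mathcal E(f_1)-\mathcal E(g)=\theta\big(H(f_1|g)+S(f_1)-S(g)\big)\geq0$. By Theorem \ref{thm:main}, $f_1$ can be made to approach $g$.
\end{proof}

\section{Two Operations That a Potential Can Perform}\label{sec:ops}

In this section and the next, $f_0\in\G$ is fixed. We denote by $\A\subset\G$ the set of final conditions of adiabatic processes that begin at $f_0$, and by $\A_k$ its closure in $L^1_k$, for $k=2,4$. Note that $\A_4\subset\A_2$.

\subsection{The Collision Rate as a Control}

\begin{lemma}\label{lem:scale}
Let $\kappa$ be smooth and positive on $[0,s_*]$, and equal to $1$ near the endpoints. Let $g$ be a solution, in the sense of Definition \ref{def:process}, of
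\begin{equation}\label{eq:kappa}
\partial_sg+w\cdot\nabla_yg-\nabla_yV(s,y)\cdot\nabla_wg=\kappa(s)Q(g).
\end{equation}
Then there is an adiabatic process that begins at $g(0)$ and ends at $g(s_*)$.
\end{lemma}

\begin{proof}
Put $\lambda=\kappa^{-1/(1+\gamma)}$ and define $t$ by $dt=\lambda^2ds$. With dots denoting $t$-derivatives, let
\[
y=x/\lambda,\qquad w=\lambda v-\dot\lambda x,\qquad U(t,x)=\lambda^{-2}V(s,x/\lambda)-\frac{\ddot\lambda}{2\lambda}|x|^2,
\]
and set $f(t,x,v)=g(s,y,w)$. If $\dot x=v$ and $\dot v=-\nabla_xU$, then $dy/ds=w$ and $dw/ds=\lambda^3\dot v-\lambda^3\ddot\lambda y=-\nabla_yV$. So characteristics correspond to characteristics. Along them, the $t$-derivative of $f$ is $\lambda^{-2}\kappa Q(g)=\lambda^{-3-\gamma}Q(g)=Q(f)$. The change of variables preserves the class of functions with Gaussian bounds, and it is the identity on phase space at both endpoints.
\end{proof}

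A \emph{drift} is a map $\Dr_t(x,v)=(x+tv,v)$. A \emph{kick} is a map $\Ki_\varphi(x,v)=(x,v+\nabla\varphi(x))$, where $\varphi$ is smooth and has bounded second derivatives. By taking $\kappa$ small we can suspend collisions, and by taking it large we can suspend transport. The next lemma, proved in Appendix \ref{app}, makes this precise.

\begin{lemma}\label{lem:limits}
Let $f\in\G$. Each of the following is a limit of final conditions of processes that begin at $f$. The convergence holds in some norm $|\cdot|_b$, and hence in $\X$ and in every $L^1_k$.
\begin{enumerate}[(a)]
\item $f\circ\Ki_\varphi^{-1}$, for any kick.
\item $f\circ\Dr_t^{-1}$, for any $t>0$.
\item $\Rel_\tau f$, for any $\tau>0$.
\item $e^{-1}f+(1-e^{-1})\rho_fM_\theta$, for any $\theta\in I$.
\end{enumerate}
In (a)--(c) the processes are adiabatic. In (d) their heating measures are multiples of $\delta_\theta$, and the multiples converge to $(1-e^{-1})(\frac32N(f)\theta-E(f))$.
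\end{lemma}

\subsection{Rearrangement}

Two nonnegative functions $f$ and $g$ are \emph{equimeasurable} if $\{f>r\}$ and $\{g>r\}$ have the same volume for every $r>0$.

\begin{proposition}\label{prop:rearr}
Let $k\in\{2,4\}$. If $f\in\A_k$, and if $g\in L^1_k$ is nonnegative and equimeasurable with $f$, then $g\in\A_k$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the set of volume-preserving bijections $T$ of $\R^6$ such that $\jb{Tz}/\jb z$ is bounded above and below and $\A_k\circ T\subset\A_k$. This set is closed under composition. It also has the following closure property.
\begin{quote}
$(*)$ If $T_n\in\Gamma$, if $\sup_{n,z}|T_nz-z|<\infty$, and if $T_n$ converges locally in measure to a volume-preserving bijection $T$ of bounded displacement, then $T\in\Gamma$.
\end{quote}
Indeed, the operators $f\mapsto f\circ T_n$ are uniformly bounded on $L^1_k$, and they converge on continuous functions of compact support.

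\emph{Step 1: Kicks and drifts.} By Lemma \ref{lem:limits} and continuity, $\Gamma$ contains all kicks and all $\Dr_{-t}$ with $t>0$. Let $\Ki$ be the kick $v\mapsto v+2x/t$. In each plane $(x_i,v_i)$, the matrix of $\Dr_{-t}\Ki$ has determinant $1$ and trace $0$, so its fourth power is the identity. Hence $\Dr_t=\Ki(\Dr_{-t}\Ki)^3\in\Gamma$.

\emph{Step 2: Hamiltonian flows.} Consider the Hamiltonian $c\cos(\xi\cdot z+\vartheta)$, with $\xi=(\xi_1,\xi_2)$. If $\xi_2=0$, its flow consists of kicks. Otherwise choose a symmetric matrix $B$ with $\xi_2+B\xi_2=\xi_1$, and let $L=\Dr_1\Ki_{x\cdot Bx/2}$. The map $L$ is symplectic, and $\xi\cdot z$ is the scalar product of $\xi_2$ with the position component of $Lz$. So the flow consists of kicks conjugated by $L$. In both cases it lies in $\Gamma$.

These vector fields are bounded and Lipschitz. The Lie-Trotter product formula and $(*)$ therefore show that $\Gamma$ contains the flow of every trigonometric polynomial. Approximation in $C^2$ gives the flow of every smooth periodic Hamiltonian. Finally, if we periodize $h\in C_c^\infty(\R^6)$ and let the period tend to infinity, $(*)$ shows that $\Gamma$ contains the flow of $h$.

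\emph{Step 3: Permutations of cubes.} The union of two adjacent cubes of a grid has the form $P\times P_1$, where $P$ is a rectangle in one of the planes $(x_i,v_i)$ and $P_1$ is a cube in the other four variables. Let $T$ be the half turn about the center of $P$ on $P\times P_1$, and the identity elsewhere. It exchanges the two cubes. We claim that $T\in\Gamma$.

Choose a smooth convex domain $P'\subset P$, symmetric about the center, that fills most of $P$. For a point $y$ of the plane, let $\alpha(y)$ be the area of the concentric dilate of $P'$ whose boundary contains $y$. Take a smooth function $F$ that is constant near $0$, vanishes near and beyond $|P'|$, and has $F'=\frac12$ on most of $(0,|P'|)$. Where $F'(\alpha)=\frac12$, the orbits of the Hamiltonian $F(\alpha)$ have period $2$. By symmetry its time-one map there is the half turn. Multiply $F(\alpha)$ by a cutoff supported in $P_1$ and equal to $1$ on most of $P_1$. The resulting time-one map is the identity outside $P\times P_1$, and it agrees with $T$ off a set of arbitrarily small volume. The claim follows from $(*)$.

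Exchanges of adjacent cubes generate all permutations. So every permutation of the cubes of a grid on $\Omega=[-R,R]^6$ is effected by a member of $\Gamma$ that is the identity outside $\Omega$.

\emph{Step 4: Conclusion.} Approximate $f\one_\Omega$ and $g\one_\Omega$ in $L^1$ by nonnegative functions $\bar f$ and $\bar g$ that vanish outside $\Omega$ and are constant on the cubes of a fine grid. Choose $T$ as in Step 3 so that $\bar f\circ T$ and $\bar g$ are similarly ordered. Then $\|\bar f\circ T-\bar g\|_0$ is the $L^1$ distance between the decreasing rearrangements of $\bar f$ and $\bar g$. Decreasing rearrangement is a contraction in $L^1$, and $f$ and $g$ have the same one. Hence
\[
\|f\circ T-g\|_0\le2\|f-\bar f\|_0+2\|g-\bar g\|_0\le 2\int_{\Omega^c}(f+g)+R^{-k-1}
\]
if the grid is fine enough. Since $\jb z^k\le CR^k$ on $\Omega$, while $T$ is the identity and $\jb z\geq R$ outside $\Omega$,
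\[
\|f\circ T-g\|_k\le C\int_{\Omega^c}(f+g)\jb z^k+C/R .
\]
The right side tends to zero as $R\to\infty$.
\end{proof}

\subsection{Relaxation of One Part of the Gas}

Let $M_+f$ be the function that equals $M[f]$ where $x_1>0$ and equals $f$ elsewhere.

\begin{proposition}\label{prop:relax}
If $f\in\A_2$, then $M_+f\in\A_2$.
\end{proposition}

\begin{proof}
The map $M_+$ is continuous (Remark \ref{rem:dct}), so we may assume that $f\in\A$. We protect the gas in $x_1<0$ by diluting it. For $\lambda>1$ let
\[
f^\lambda(x,v)=f(x,v)\ \text{ if }x_1>0,\qquad f^\lambda(x,v)=f(x/\lambda,\lambda v)\ \text{ if }x_1\le0 .
\]
By Proposition \ref{prop:rearr} there are $f_n\in\A$ that converge to $f^\lambda$ in $L^1_4$. Along a subsequence, $f_n(x,\cdot)\to f^\lambda(x,\cdot)$ in $L^1_4(dv)$ for almost every $x$. Each $\Rel_\tau f_n$ lies in $\A_2$, by Lemma \ref{lem:limits}(c). By (R3) and Remark \ref{rem:dct}, $\Rel_\tau f^\lambda\in\A_2$.

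For $x_1\le0$, the homogeneity of $Q$ gives
\[
(\Rel_\tau f^\lambda)(x,v)=(\Rel_{\tau\lambda^{-3-\gamma}}f)(x/\lambda,\lambda v).
\]
Proposition \ref{prop:rearr} allows us to undo the dilation. Thus $\A_2$ contains the function that equals $\Rel_\tau f$ for $x_1>0$ and equals $\Rel_{\tau\lambda^{-3-\gamma}}f$ for $x_1\le0$. Let $\lambda\to\infty$ and then $\tau\to\infty$, using (R2) and Remark \ref{rem:dct}.
\end{proof}

\section{Reversible Conversion by Means of a Small Reservoir}\label{sec:conv}

By Proposition \ref{prop:rearr}, membership in $\A_2$ depends only on how the values of a function are distributed.

\begin{definition}
The \textbf{profile} $[f]$ of a nonnegative $f\in L^1_2$ is the measure on $(0,\infty)$ that assigns to each Borel set the volume of its preimage under $f$. The set of all profiles is $\Pro$. A profile is \textbf{attainable} if it is the profile of a member of $\A_2$. In that case $\A_2$ contains every nonnegative function in $L^1_2$ with that profile.
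\end{definition}

The set $\Pro$ is a convex cone, for the following two reasons.
\begin{enumerate}[(P1)]
\item The function $f(\eps^{-1/6}z)$ has profile $\eps[f]$. Its $L^1_2$ norm is $O(\eps)$ as $\eps\to0$.
\item A sum $[f_1]+\dots+[f_n]$ is the profile of a function supported in any prescribed half-space $\{x_1>R\}$ or $\{x_1<R\}$, with norm at most $C_{n,R}\sum\|f_i\|_2$. To see this, cut each $f_i$ into the slabs $j\le x_1<j+1$, and translate the pieces to disjoint slabs of the half-space in order of increasing $|j|$.
\end{enumerate}
Let $\Lambda\subset\R^3$ be a bounded set of positive volume, let $\sigma\in L^1_2(dv)$ be nonnegative, and let $\mu\in\Pro$. If we place $\mu$ in $\{x_1<0\}$ and $\Lambda$ in $\{x_1>0\}$, Proposition \ref{prop:relax} gives the rule
\begin{equation}\label{eq:rule}
\mu+[\one_\Lambda\sigma]\ \text{ attainable}\quad\Longrightarrow\quad\mu+[\one_\Lambda M[\sigma]]\ \text{ attainable}.
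\end{equation}

A \emph{block} is a function $\one_\Lambda(x)M(v)$, where $M$ is a Maxwellian. Let $m$ be its mass and $p$ its \emph{peak}, that is, its maximum value. Direct computation shows that, for $0<r<p$,
\begin{equation}\label{eq:block}
|\{\one_\Lambda M>r\}|=\frac{4m}{3\sqrt\pi\,p}\Big(\log\frac pr\Big)^{3/2},\qquad S(\one_\Lambda M)=m\big(\tfrac32-\log p\big).
\end{equation}
So the profile of a block depends only on $m$ and $p$, or equivalently on its mass and entropy. We denote it by $\beta(m,p)$. Either $\Lambda$ or the temperature of $M$ can be prescribed freely, and $\eps\beta(m,p)=\beta(\eps m,p)$.

\subsection{Making the Reservoir}

\begin{lemma}\label{lem:cold}
For every $p_*>0$ there are $c>0$, $p>p_*$ and $\zeta\in\Pro$ such that
\[
(1-\eps)[f_0]+\eps\zeta+\beta(\eps c,p)
\]
is attainable for every $\eps\in(0,1)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a unit cube. There is a radially decreasing $\sigma(v)$ with $[\one_\Lambda\sigma]=[f_0]$. It decays exponentially, because $f_0$ has a Gaussian bound. Apply \eqref{eq:rule} to $\sigma$ over a set of volume $\eps$. We find that $(1-\eps)[f_0]+\eps\beta(m_0,p_0)$ is attainable, with $m_0$ and $p_0$ independent of $\eps$.

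Now represent the block by a centered Maxwellian of temperature $\theta$. Set aside the part where $|v|^2>2\theta L$, and apply \eqref{eq:rule} to the remainder. The fractions of mass and energy set aside are $P_{3/2}(L)$ and $P_{5/2}(L)$, where $P_a(L)=\int_L^\infty u^{a-1}e^{-u}du\big/\int_0^\infty u^{a-1}e^{-u}du$. Over a fixed spatial set, the peak of a centered block is proportional to $(\text{mass})^{5/2}(\text{energy})^{-3/2}$. So the peak is multiplied by
\[
(1-P_{3/2}(L))^{5/2}\,(1-P_{5/2}(L))^{-3/2}.
\]
This factor exceeds $1$ for large $L$, because both fractions tend to zero and $P_{5/2}/P_{3/2}\to\infty$. It does not depend on the block. Finitely many repetitions therefore raise the peak above $p_*$. The parts set aside have total profile $\eps\zeta$, with $\zeta$ independent of $\eps$.
\end{proof}

\subsection{Using the Reservoir}

The next lemma is the heart of the proof. Its point is that the mass $m$ of the reservoir may be arbitrarily small.

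\begin{lemma}\label{lem:convert}
Let $F$ and $G$ be measurable functions with values in $[0,K]$ that vanish outside a bounded measurable set $A\subset\R^6$. Suppose that $N(F)=N(G)$ and $S(F)\le S(G)$. Let $\mu\in\Pro$, $m>0$ and $p>K+2$. If $\mu+[F]+\beta(m,p)$ is attainable, then so is $\mu+[G]+\beta(m,p')$, where
\[
p'=p\,\exp\frac{S(G)-S(F)}{m}\ \geq\ p .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction to a small set $A$.} Let $C_K=K+3+2\max_{0\le r\le K+2}|r\log r|$. Let $\mathscr C$ be the compact set of pairs (mass, entropy) that differ from those of $\beta(m,p)$ by at most $C_K|A|$ in each coordinate. We may assume that
\begin{equation}\label{eq:small}
\text{every pair in $\mathscr C$ belongs to a block of positive mass and peak greater than $K+2$.}
\end{equation}
Indeed, by (P1), $[F]/n$ and $[G]/n$ are the profiles of functions that satisfy the hypotheses on a set of volume $|A|/n$. We can convert these $n$ portions one at a time, including the others in $\mu$. After $j$ conversions the peak is $p(p'/p)^{j/n}$, which lies in the compact interval $[p,p']$. So one large $n$ ensures \eqref{eq:small} for every portion.

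\emph{Step 2: A single exchange.} Fix $\delta\in(0,1)$ and let $J_i=[i\delta,(i+1)\delta)$. By \eqref{eq:block}, \eqref{eq:small} and compactness, there is $w>0$ with the following property. Every block with parameters in $\mathscr C$ takes values in $J_i$ on a set of volume at least $w$, for each $1\le i\le K/\delta+1$. Partition $A$ into finitely many \emph{cells} of volume at most $w$, on each of which $F$ takes values in a single $J_i$ and so does $G$.

Suppose that we have attained $\mu+[\tilde F]+\beta(\tilde m,\tilde p)$, where $\tilde F$ vanishes outside $A$ and the block has parameters in $\mathscr C$. Suppose that $\tilde F$ takes values in $J_j$ on a cell $Z$. Let $i=j\pm1$, with $1\le i\le K/\delta+1$. Represent the block as $\one_\Lambda M$, with $\Lambda$ a unit cube. Choose $W\subset\R^3$ with $|W|=|Z|$ on which $M$ takes values in $J_i$.

We exchange the contents of $Z$ and $\Lambda\times W$. That is, we let $\sigma$ equal $M$ outside $W$ and have on $W$ the distribution of values that $\tilde F$ has on $Z$. We then redefine $\tilde F$ on $Z$ to have the distribution of values that $M$ has on $W$. The total profile is unchanged. By \eqref{eq:rule}, we may now replace $\sigma$ by $M[\sigma]$.

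The result is an attainable profile of the same form, in which $\tilde F$ takes values in $J_i$ on $Z$. The total mass of $\tilde F$ and the block is unchanged. By \eqref{eq:gibbs} and $\log r\le r-1$, their total entropy has increased by an amount between $0$ and
\begin{equation}\label{eq:cost}
H(\sigma|M)\le\int_W\frac{(\sigma-M)^2}{M}\,dv\le\frac{(2\delta)^2}{i\delta}|Z|=\frac{4\delta}{i}|Z| .
\end{equation}

\emph{Step 3: Iteration.} Begin with $\tilde F=F$ and treat the cells in turn. If $G$ takes values in $J_k$ on a cell, move the index of that cell monotonically, by unit steps, to $\max(k,1)$. By \eqref{eq:cost}, the total entropy produced up to any stage is at most $e(\delta)|A|$, where
\[
e(\delta)=4\delta\sum_{1\le i\le K/\delta+1}\frac1i\ \longrightarrow\ 0\qquad(\delta\to0).
\]
We must check that the block remains in $\mathscr C$. After each exchange $0\le\tilde F\le K+2$. The mass of the block is $m+N(F)-N(\tilde F)$. Its entropy is the initial one, plus $S(F)-S(\tilde F)$, plus the entropy produced. If $e(\delta)\le1$, both differ from their initial values by at most $C_K|A|$. By induction, every exchange can be made.

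We arrive at an attainable profile $\mu+[F_\delta]+\beta(m_\delta,p_\delta)$ with $|F_\delta-G|\le2\delta$ on $A$. As $\delta\to0$, the same balances of mass and entropy give $m_\delta\to m$ and $p_\delta\to p'$. Realize $\mu$ by a fixed function in $\{x_1<0\}$, the block by a centered Maxwellian over the cube $(0,1)^3$, and $[F_\delta]$ by a fixed translate of $F_\delta$ in $\{x_1>1\}$. These members of $\A_2$ converge in $L^1_2$ to a function with profile $\mu+[G]+\beta(m,p')$, and $\A_2$ is closed.
\end{proof}

\begin{proposition}\label{prop:weak}
If $g\in\X$, $N(g)=N(f_0)$ and $S(g)\geq S(f_0)$, then $g\in\A_2$.
\end{proposition}

\begin{proof}
By Remark \ref{rem:approx} we may assume that $g$ is bounded, is supported in a ball $\{|z|\le R\}$, and satisfies $S(g)>S(f_0)$. For $r>R$ let $F=f_0\one_{\{|z|\le r\}}$ and $G=(N(F)/N(f_0))\,g$. If $r$ is large, then $S(F)<S(G)$. Let $K$ bound $f_0$ and $g$, and apply Lemma \ref{lem:cold} with $p_*=K+2$.

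We have $[f_0]=[F]+[f_0-F]$. Lemma \ref{lem:convert}, applied to the dilates of $F$ and $G$ with profiles $(1-\eps)[F]$ and $(1-\eps)[G]$, shows that
\[
(1-\eps)[G]+(1-\eps)[f_0-F]+\eps\zeta+\beta(\eps c,p_\eps)
\]
is attainable for some $p_\eps\geq p$. The last term is the profile of a block of temperature $1$ over a ball centered at the origin. That ball has volume at most $\eps c/p$, so the block has norm $O(\eps)$.

Realize the first term by $G((1-\eps)^{-1/6}z)$, which vanishes for $x_1>R$. By (P1) and (P2), the other three can be realized in $\{x_1>R\}$ by a function of norm at most $C_R\|f_0-F\|_2+O(\eps)$. Let $\eps\to0$ and then $r\to\infty$. The resulting members of $\A_2$ converge to $g$.
\end{proof}

\subsection{Convergence of the Entropy}

\begin{lemma}\label{lem:unbounded}
The entropy is unbounded above on $\A$.
\end{lemma}

\begin{proof}
Let $N=N(f_0)$. Let $g$ have mass $N$ and be uniform on $B\times B$, where $B\subset\R^3$ is a ball so large that $S(g)\geq S(f_0)$. By scaling, $\|g-M[g]\|_0=c_0N$ with an absolute constant $c_0>0$. Proposition \ref{prop:weak} and the continuity of $M$ give $f\in\A$ with $\|f-M[f]\|_0\geq c_0N/2$. By (R2), \eqref{eq:gibbs}, Fatou's lemma and Pinsker's inequality,
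\[
\liminf_{\tau\to\infty}S(\Rel_\tau f)-S(f)\geq H(f|M[f])\geq\frac{\|f-M[f]\|_0^2}{2N}\geq\frac{c_0^2N}{8}.
\]
By Lemma \ref{lem:limits}(c), some member of $\A$ has entropy at least $S(f_0)+c_0^2N/10$. The gain depends only on $N$, so the argument can be repeated from that condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $(i)$. By Lemma \ref{lem:unbounded}, some adiabatic process that begins at $f$ reaches an entropy greater than $S(g)$. Entropy is continuous along it, so we can stop it at a condition $f_0\in\G$ with $S(f_0)=S(g)$. By Proposition \ref{prop:weak}, it can be continued adiabatically to conditions $f_n$ with $\|f_n-g\|_2\to0$. The $H$-theorem gives $S(f_n)\geq S(g)$, and upper semicontinuity gives $\limsup S(f_n)\le S(g)$. Hence $d(f_n,g)\to0$.
\end{proof}

\section{Uniqueness of Entropy and Temperature}\label{sec:temp}

\subsection{The Converse of the Clausius-Duhem Inequality}

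In the framework of \cite[Corollary 5.3]{FL2}, a theory with an essentially unique Clausius-Duhem pair and an irreversible process has a closed process cone that fills the whole half-space allowed by the Clausius-Duhem inequality. For the gas we prove the corresponding property directly. No passage to multiples of processes is needed.

\begin{theorem}\label{thm:CD}
Let $f\in\G$ and $g\in\X$, and let $q$ be a finite signed Borel measure on $I$. The following are equivalent:
\begin{enumerate}[(i)]
\item $N(g)=N(f)$ and $S(g)-S(f)\geq\int_Idq/\theta$.
\item There is a sequence of processes, all beginning at $f$, whose final conditions converge to $g$ in $\X$ and whose heating measures converge weak-star to $q$.
\end{enumerate}
\end{theorem}

One lemma is needed. It says that heat can be exchanged with a single bath almost reversibly.

\begin{lemma}\label{lem:iso}
Let $f\in\G$, $\theta\in I$, $h\in\R$ and $\eps>0$. There is a process that begins at $f$, has heating measure $h'\delta_\theta$ with $|h'-h|<\eps$, and increases the entropy by at most $h'/\theta+\eps$.
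\end{lemma}

\begin{proof}
Let $N=N(f)$. For large $n$ define $r>0$ by $\frac32(1-e^{-1})N\theta(1-r)=h/n$. We perform the following two steps $n$ times. First, use Theorem \ref{thm:main} to approach a centered block $B$ of temperature $r\theta$ that has the current mass and entropy. Let $\tilde f$ be the condition reached. Second, apply Lemma \ref{lem:limits}(d) to $\tilde f$.

The entropy produced in the first step can be made arbitrarily small. The heat received in the second can be made arbitrarily close to $h/n$. To estimate the entropy produced in the second step, put
\[
\Delta(\tilde f)=H(\tilde f|\rho_{\tilde f}M_\theta)=-S(\tilde f)+\frac{E(\tilde f)}{\theta}-\int\rho_{\tilde f}\log\rho_{\tilde f}\,dx+\tfrac32N\log(2\pi\theta).
\]
The operation in Lemma \ref{lem:limits}(d) preserves the density. So the increase of entropy, less the heat divided by $\theta$, equals the decrease of $\Delta$. This is at most $\Delta(\tilde f)$. Since $\Delta$ is upper semicontinuous on $\X$, we can make $\Delta(\tilde f)$ exceed
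\[
\Delta(B)=\tfrac32N(r-1-\log r)=O(n^{-2})
\]
by as little as we wish. The total over the $n$ repetitions is therefore $O(1/n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CD}]
That $(ii)$ implies $(i)$ follows from \eqref{eq:CD}. Assume $(i)$, and choose $g'$ close to $g$ with the same mass and $S(g')>S(g)$. By lumping $q$ on a fine partition of $I$, approximate it by a measure $\sum h_j\delta_{\theta_j}$, of no greater total variation, with $\sum h_j/\theta_j<S(g')-S(f)$. Apply Lemma \ref{lem:iso} to each pair $(\theta_j,h_j)$ in turn. If $\eps$ is small, the condition reached has entropy less than $S(g')$. Theorem \ref{thm:main} then takes it adiabatically as close to $g'$ as we wish.
\end{proof}

\begin{corollary}[Essential uniqueness]\label{cor:unique}
Fix a mass $N$. Let $\tilde S$ be a continuous function on the conditions of mass $N$, and let $T:I\to(0,\infty)$ be continuous. Suppose that
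\[
\tilde S(f(t_*))-\tilde S(f(0))\geq\int_I\frac{dq}{T}
\]
for every process of that mass. Then there are constants $\alpha>0$ and $\alpha'$ such that $T(\theta)=\alpha\theta$ and $\tilde S=S/\alpha+\alpha'$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:CD} and continuity, $\tilde S(g)-\tilde S(f)\geq\int dq/T$ whenever $(f,g,q)$ satisfies $(i)$ of that theorem. Take $g=f$ and $q=\pm(\theta_1\delta_{\theta_1}-\theta_2\delta_{\theta_2})$; these are the Carnot elements of \cite{FL2}. We find that $T(\theta)/\theta$ is a constant $\alpha$. Next take $f,g\in\G$ and $q=\theta(S(g)-S(f))\delta_\theta$. We find that $\tilde S(g)-\tilde S(f)\geq(S(g)-S(f))/\alpha$. Exchanging $f$ and $g$ gives equality, and $\G$ is dense.
\end{proof}

\subsection{Functions of the Local State}

The temperature in Corollary \ref{cor:unique} belongs to the baths. In continuum thermodynamics \cite{CN} one asks for more: a specific entropy $\eta$ and a temperature $T$, both functions of the local state, such that
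\begin{equation}\label{eq:localCD}
\partial_t(\rho\eta)+\operatorname{div}\big(\rho\eta u+\mathbf j_Q/T\big)\geq0 .
\end{equation}
Here $u$ is the mean velocity and $\mathbf j_Q(\sigma)=\frac12\int(v-u)|v-u|^2\sigma\,dv$ is the heat flux. It is well known that Boltzmann's entropy flux $\mathbf j_S(\sigma)=-\int(v-u)\sigma\log\sigma\,dv$ is not in general a multiple of $\mathbf j_Q$ \cite{Muller}. One might hope to recover \eqref{eq:localCD} with some other entropy. Uniqueness rules this out.

\begin{theorem}\label{thm:local}
Let $\eta$ be a function of the nonzero local states of finite mass, energy and entropy. Suppose that $\tilde S(f)=\int\rho_f\,\eta(f(x,\cdot))\,dx$ is defined and continuous on $\X$, and is nondecreasing in adiabatic processes.
\begin{enumerate}[(i)]
\item There are constants $a\geq0$ and $b$ such that $\rho\,\eta(\sigma)=a\,s(\sigma)+b\rho$ for every state $\sigma$, where $\rho=\int\sigma\,dv$.
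\item Let $T$ be a positive function of the local state that is continuous along uniformly convergent sequences with a common Gaussian bound. Then \eqref{eq:localCD} fails, in the sense of distributions, for some adiabatic process of positive density.
\end{enumerate}
\end{theorem}

\begin{proof}
$(i)$ By Corollary \ref{cor:order}, $\tilde S=\Psi(N,S)$. Blocks realize all values of $(N,S)$ and depend continuously on them, and $\tilde S$ is additive over blocks on disjoint spatial sets. So $\Psi$ is continuous and additive on $(0,\infty)\times\R$. Hence $\Psi=aS+bN$, with $a\geq0$. Now evaluate $\tilde S$ at $\one_\Lambda\sigma$, where $\Lambda$ is a unit cube.

$(ii)$ Suppose that \eqref{eq:localCD} always holds. Let $M=e^{-|v|^2}$ and $\sigma_r=M(1+r\phi)$ for $0\le r\le1$, where $\phi$ is continuous, has compact support, and satisfies $|\phi|\le\frac12$. For a continuous $\vartheta:\R\to[0,1]$ and $\eps>0$, consider the process with $U=0$ that begins at $e^{-|x|^2}\sigma_{\vartheta(x_1/\eps)}(v)$. It exists for a short time by Lemma \ref{lem:stab}.

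The loss term gives $f(t,x+tv,v)\geq f(0,x,v)e^{-Ct\jb v}$, so $|\log f|\le C\jb z^2$. The balances $\partial_t\rho+\operatorname{div}(\rho u)=0$ and $\partial_ts+\operatorname{div}(su+\mathbf j_S)=\Pi$ therefore hold, with $\Pi=-\int Q(f)\log f\,dv$. Together with $(i)$ and \eqref{eq:localCD}, they give
\[
a\Pi+\operatorname{div}\mathbf Y\geq0,\qquad \mathbf Y=\mathbf j_Q/T-a\,\mathbf j_S .
\]
Both $\Pi$ and $\mathbf Y$ are continuous in $(t,x)$, so this holds at $t=0$, where $\Pi$ is bounded independently of $\eps$. Test it against $\eps^{-2}\chi(x/\eps)$, with $0\le\chi\in C_c^\infty$, and let $\eps\to0$. We obtain $\int\nabla\chi(y)\cdot\mathbf Y(\sigma_{\vartheta(y_1)})\,dy\le0$. Thus $Y_1(\sigma_{\vartheta(y_1)})$ is nondecreasing in $y_1$. Since $\vartheta$ is arbitrary, $Y_1(\sigma_1)=Y_1(M)=0$.

Now choose $\phi\neq0$ supported in $\{v_1>0\}$ and orthogonal in $L^2(M\,dv)$ to $1$, $v$, $|v|^2$ and $v|v|^2$. Then $\sigma_1$ has $u=0$ and $\mathbf j_Q=0$, while the first component of $\mathbf j_S$ is
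\[
-\int v_1M\big((1+\phi)\log(1+\phi)-\phi\big)\,dv<0 .
\]
Hence $a=0$. Next choose $\phi$ orthogonal to $1$ and $v$, but not to $v_1|v|^2$. Then the first component of $\mathbf j_Q(\sigma_1)$ is nonzero, and so $Y_1(\sigma_1)\neq0$. This is a contradiction.
\end{proof}

\begin{rem}
There is no conflict with the existence theorem of \cite{FL1}. That theorem assumes a compact state space, and to obtain \eqref{eq:localCD} from it one must impose the Kelvin-Planck law on every sub-body. In a kinetic gas, molecules cross the boundary of a sub-body, and they can carry entropy across it without carrying heat. The gas as a whole does obey the Second Law, by \eqref{eq:CD}.
\end{rem}

\section{Concluding Remarks: What Remains of Equilibrium}\label{sec:concl}

For the Boltzmann gas, uniqueness of entropy does not confine its domain to equilibrium. Every condition is reversibly connected to every other of the same mass and entropy, and the connection is made by external potentials alone. Temperature behaves differently. It is unique as a scale for the baths, but it does not exist as a function of the local state of the gas.

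The proof also shows what survives of the classical picture. In Lemma \ref{lem:convert} collisions act only in the reservoir, which is always nearly Maxwellian. All the remaining gas is as far from equilibrium as one pleases, and is kept too dilute to collide. A reversible process thus needs near-equilibrium only in an arbitrarily small part of the body at any one time.

The limits of the results should be kept in mind. The controllability is approximate, and we give no bound on the duration of the processes or on the size and complexity of the potentials. The gas has one species and moves in the whole space. Its local states are not confined to a compact set, so the results are counterparts of those in \cite{FL2} and not instances of them. Finally, the Boltzmann equation is taken as the constitutive law under arbitrary body forces, as is customary in continuum thermodynamics. We make no claim about its derivation from particle mechanics under such forces. Whether the analogue of Theorem \ref{thm:main} holds for reacting mixtures remains open.

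\appendix
\appendixpage
\addappheadtotoc

\section{Existence and Stability of Processes}\label{app}

To treat \eqref{eq:B} and \eqref{eq:kappa} together, let the right side of the equation be
\[
\mathcal N_t(f)=\kappa(t)Q(f)+\nu(t)(\rho_fM_{\theta(t)}-f),
\]
with $\kappa\geq0$ continuous. Let $\Phi_t$ be the characteristic flow. Since $\nabla_x^2U$ is bounded, there is an integrable function $\ell$ with $|\frac{d}{dt}\log\jb{\Phi_tz}^2|\le\ell(t)$ for all $z$.

\begin{lemma}\label{lem:stab}
Suppose that $\int_0^{t_*}(\ell+\kappa+\nu)\,dt\le\tau$. Let $f_0(z)$ and $g(t,z)$ be continuous and nonnegative, with $\sup_t|g(t)|_a\le A$. Suppose that the residual
\[
r(t,z)=g(t,\Phi_tz)-f_0(z)-\int_0^t\mathcal N_s(g(s))(\Phi_sz)\,ds
\]
satisfies $\sup_t|r(t)|_a\le\eps$. There are positive constants $\eps_0$, $b$ and $C$, depending only on $a$, $A$, $\tau$ and $I$, with the following property. If $\eps\le\eps_0$, there is a continuous nonnegative solution $f$ on $[0,t_*]$ with $f(0)=f_0$ and $\sup_t|f(t)-g(t)|_b\le C\eps$.

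Solutions with a uniform Gaussian bound are determined by their initial values. The same assertions hold for the homogeneous equation.
\end{lemma}

\begin{proof}
We may assume that $a\le1/(2\max I)$. Put $b=ae^{-\tau}$. In $\mathcal N_t$, replace $f$ by $|f|$ in the two gain terms and in the collision frequency. This changes nothing for nonnegative $f$. A solution of the modified equation satisfies $\dot f\geq-cf$ along each characteristic, with $c$ bounded there, and so it is nonnegative.

Let $b\le\alpha\le a$ and $|g_1|_\alpha,|g_2|_\alpha\le A+1$. Since collisions conserve $|v|^2+|v_*|^2$,
\begin{equation}\label{eq:lip}
|\mathcal N_t(g_1)-\mathcal N_t(g_2)|(z)\le C_1(\kappa+\nu)\,\jb z\,e^{-\alpha\jb z^2}|g_1-g_2|_\alpha ,
\end{equation}
where $C_1$ depends only on $a$, $b$, $A$ and $I$. Define
\[
k(t)=\int_0^t(\kappa+\nu),\qquad a(t)=a\,e^{-k(t)-\int_0^t\ell}\in[b,a],\qquad W(t,z)=a(t)\jb{\Phi_tz}^2 .
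\]
Then $\partial_tW\le-(\kappa+\nu)W$. In particular $W\le a\jb z^2$, so that $|r|\le\eps e^{-W}$. With $L=C_1^2/b$, we have $2C_1\jb{\Phi_tz}\le L+W$. Therefore
\begin{equation}\label{eq:weight}
\int_0^tC_1(\kappa+\nu)\jb{\Phi_sz}\,e^{Lk-W}ds\le\tfrac12\int_0^t\partial_s\big(e^{Lk-W}\big)\,ds\le\tfrac12e^{Lk(t)-W(t,z)} .
\end{equation}

Write $f=g+h$. The equation becomes
\[
h(t,\Phi_tz)=-r(t,z)+\int_0^t\big(\mathcal N_s(g+h)-\mathcal N_s(g)\big)(\Phi_sz)\,ds .
\]
Give the continuous functions $h$ the norm $\sup_{t,z}|h(t,\Phi_tz)|e^{W-Lk}$. If this norm is at most $2\eps$, then $|h(t)|_{a(t)}\le2\eps e^{L\tau}$. Take $\eps_0=\frac12e^{-L\tau}$. By \eqref{eq:lip} and \eqref{eq:weight}, the right side then maps the ball of radius $2\eps$ into itself and contracts by the factor $\frac12$. Its fixed point gives the solution.

For uniqueness, choose $a$ and $A$ to accommodate two given solutions. The same estimate bounds the norm of their difference by half of itself. The proof is unchanged when $x$ is absent.
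\end{proof}

Taking $g(t)=f_0\circ\Phi_t^{-1}$ shows that a solution always exists for a short time. For given controls, that time depends only on a Gaussian bound for $f_0$.

\begin{lemma}\label{lem:hom}
If $f\in\G$ and $\tau_*<\infty$, then $\Rel_\tau f(z)$ is continuous in $(\tau,z)\in[0,\tau_*]\times\R^6$ and has a uniform Gaussian bound there.
\end{lemma}

\begin{proof}
Fix $x_0$. Short-time existence, uniqueness and (R1) show, step by step in $\tau$, that $\Rel_\tau f(x_0,v)$ is continuous in $(\tau,v)$. For small $a$, the map $x\mapsto f(x,\cdot)$ is continuous in the norm $|\cdot|_a$ on functions of $v$, and $|f(x,\cdot)|_a\le Ce^{-a|x|^2}$.

Apply the homogeneous form of Lemma \ref{lem:stab} with initial value $f(x,\cdot)$ and $g=\Rel_\tau f(x_0,\cdot)$. This gives continuity at $x_0$, and a Gaussian bound in $v$ that is uniform for $x$ near $x_0$. Apply it next with $g=0$. This gives $|\Rel_\tau f(x,\cdot)|_b\le Ce^{-a|x|^2}$ for all large $|x|$. The remaining values of $x$ form a compact set, which is covered by finitely many of the neighborhoods above.
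\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limits}]
In each case we give controls and approximate solutions $g$ that depend on a parameter $\eps\to0$. The integral $\int(\ell+\kappa+\nu)$ stays bounded, and the functions $g$ have a common Gaussian bound. We show that the residual tends to zero in some norm $|\cdot|_a$. Lemma \ref{lem:stab}, together with Lemma \ref{lem:scale} when $\kappa\not\equiv1$, then supplies the processes. We use the fact that locally uniform convergence, with a common Gaussian bound, implies convergence in $|\cdot|_a$ for all small $a$.

(a) On $[0,\eps]$ take $U=-\varphi/\eps$, $\kappa=1$, $\nu=0$ and $g(t)=f\circ\Phi_t^{-1}$. The residual is $O(\eps)$. In the time variable $t/\eps$ the characteristics satisfy $x'=\eps v$, $v'=\nabla\varphi(x)$. So $\Phi_\eps^{-1}\to\Ki_\varphi^{-1}$ locally uniformly.

(b) On $[0,t]$ take $U=0$, $\nu=0$ and $g(s)=f\circ\Dr_s^{-1}$. Choose $\kappa$ as in Lemma \ref{lem:scale}, with $\int\kappa\le\eps$. The residual is $O(\eps)$.

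(c) On $[0,\eps]$ take $U=0$ and $\nu=0$. Choose $\kappa$ as in Lemma \ref{lem:scale}, with $\int\kappa=\tau$. Let $g(t)=\Rel_{k(t)}f$, where $k(t)=\int_0^t\kappa$. The residual is
\[
f(\Dr_tz)-f(z)+\int_0^t\kappa(s)\big(Q(g(s))(\Dr_tz)-Q(g(s))(\Dr_sz)\big)\,ds .
\]
By Lemma \ref{lem:hom}, $Q(\Rel_kf)(z)$ is continuous in $(k,z)\in[0,\tau]\times\R^6$ and has a uniform Gaussian bound. So the residual tends to zero.

(d) On $[0,\eps]$ take $U=0$, $\kappa=1$, $\nu=1/\eps$ and $g(t)=e^{-t/\eps}f+(1-e^{-t/\eps})\rho_fM_\theta$. Then $\partial_tg=\nu(\rho_gM_\theta-g)$. The residual has the form displayed in (c), with the bath term in place of $\kappa Q$, plus a collision term that is $O(\eps)$. It therefore tends to zero. The solution is uniformly close to $g$, so the heat received tends to
\[
\int_0^\eps\nu\big(\tfrac32N(f)\theta-E(g(t))\big)\,dt=(1-e^{-1})\big(\tfrac32N(f)\theta-E(f)\big).\qedhere
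\]
\end{proof}

\begin{rem}[\emph{Proof of \eqref{eq:CD}}]
The flow preserves volume, and the Gaussian bound justifies integration of the equation. This gives conservation of mass and, by dominated convergence, continuity of $S$. Let $F=f+\eps e^{-|z|^2}$, so that $|\log F|\le|\log\eps|+C\jb z^2$. Along characteristics, $\dot F$ differs from $\mathcal N_t(F)$ by $\eps$ times a function with a Gaussian bound. Hence
\[
\tfrac{d}{dt}S(F)=-\int\mathcal N_t(F)\log F\,dz+O(\eps|\log\eps|).
\]
Boltzmann's inequality gives $\int Q(F)\log F\le0$. The monotonicity of the logarithm gives
\[
-\int(\rho_FM_\theta-F)\log F\geq-\int(\rho_FM_\theta-F)\log(\rho_FM_\theta)=\frac{\frac32N(F)\theta-E(F)}{\theta}.
\]
Integrate in time and let $\eps\to0$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BBBH} G. Basile, D. Benedetto, L. Bertini, D. Heydecker, Large time analysis of the rate function associated to the Boltzmann equation: dynamical phase transitions, arXiv:2501.00402.

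\bibitem{BT} P. Berger, D. Turaev, Generators of groups of Hamiltonian maps, arXiv:2210.14710.

\bibitem{CN} B. D. Coleman, W. Noll, The thermodynamics of elastic materials with heat conduction and viscosity, Arch. Ration. Mech. Anal. 13 (1963), 167--178.

\bibitem{DiBlasio} G. Di Blasio, Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case, Comm. Math. Phys. 38 (1974), 331--340.

\bibitem{FL1} M. Feinberg, R. B. Lavine, Entropy and thermodynamic temperature in nonequilibrium classical thermodynamics as immediate consequences of the Hahn-Banach theorem: I. Existence, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{FL2} M. Feinberg, R. B. Lavine, Entropy and thermodynamic temperature in nonequilibrium classical thermodynamics as immediate consequences of the Hahn-Banach theorem: II. Properties, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{FL3} M. Feinberg, R. B. Lavine, How the Hahn-Banach theorem sheds bright light on fundamental questions in classical thermodynamics, arXiv:2604.22717.

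\bibitem{GPV} I. M. Gamba, V. Panferov, C. Villani, Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, Arch. Ration. Mech. Anal. 194 (2009), 253--282.

\bibitem{Gardner} C. S. Gardner, Bound on the energy available from a plasma, Phys. Fluids 6 (1963), 839--840.

\bibitem{GMRT} D. Gu\'ery-Odelin, J. G. Muga, M. J. Ruiz-Montero, E. Trizac, Nonequilibrium solutions of the Boltzmann equation under the action of an external force, Phys. Rev. Lett. 112 (2014), 180602.

\bibitem{Hasegawa} H.-H. Hasegawa, J. Ishikawa, K. Takara, D. J. Driebe, Generalization of the second law for a nonequilibrium initial state, Phys. Lett. A 374 (2010), 1001--1004.

\bibitem{Hess} H. F. Hess, Evaporative cooling of magnetically trapped and compressed spin-polarized hydrogen, Phys. Rev. B 34 (1986), 3476--3479.

\bibitem{KPS} B. Kazandjian, E. Pozzoli, M. Sigalotti, Orbits and attainable Hamiltonian diffeomorphisms of mechanical Liouville equations, arXiv:2509.24960.

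\bibitem{KP} W. Ketterle, D. E. Pritchard, Atom cooling by time-dependent potentials, Phys. Rev. A 46 (1992), 4051--4054.

\bibitem{Lax} P. D. Lax, Approximation of measure preserving transformations, Comm. Pure Appl. Math. 24 (1971), 133--135.

\bibitem{LY} E. H. Lieb, J. Yngvason, The entropy concept for non-equilibrium states, Proc. R. Soc. A 469 (2013), 20130408.

\bibitem{McKean} H. P. McKean, Entropy is the only increasing functional of Kac's one-dimensional caricature of a Maxwellian gas, Z. Wahrsch. Verw. Gebiete 2 (1963), 167--172.

\bibitem{MW} S. Mischler, B. Wennberg, On the spatially homogeneous Boltzmann equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 467--501.

\bibitem{Mouhot} C. Mouhot, Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials, Comm. Math. Phys. 261 (2006), 629--672.

\bibitem{Muller} I. M\"uller, On the entropy inequality, Arch. Ration. Mech. Anal. 26 (1967), 118--141.

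\bibitem{Pinkse} P. W. H. Pinkse, A. Mosk, M. Weidem\"uller, M. W. Reynolds, T. W. Hijmans, J. T. M. Walraven, Adiabatically changing the phase-space density of a trapped Bose gas, Phys. Rev. Lett. 78 (1997), 990--993.

\bibitem{SSP} P. Skrzypczyk, A. J. Short, S. Popescu, Work extraction and thermodynamics for individual quantum systems, Nature Commun. 5 (2014), 4185.

\bibitem{Ukai} S. Ukai, The Boltzmann-Grad limit and Cauchy-Kovalevskaya theorem, Japan J. Indust. Appl. Math. 18 (2001), 383--392.

\bibitem{Ved} V. V. Vedenyapin, Differential forms in spaces without a norm. A theorem on the uniqueness of Boltzmann's $H$-function, Russian Math. Surveys 43:1 (1988), 193--219.

\end{thebibliography}

\end{document}
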